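\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}{Remark}[thm]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\wh}{\widehat{\omega}}
\newcommand{\bp}{\bar\partial}
\newcommand{\ua}{u_{app}}
\newcommand{\bg}{\mathbf{g}}

\begin{document}

\title{Global solutions to quasilinear wave equations violating the null condition in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scalar quasilinear wave equations in two space dimensions whose quadratic terms violate the null condition in every direction. We prove future global existence for an open set of small smooth data, with no symmetry assumption. This set is described by a sign condition on the radiation field. The data may decay like $|x|^{-1/2}$, which is the fastest power compatible with that condition. The second derivatives of the solutions decay like $t^{-1}$, with a leading coefficient that does not depend on the data. As applications, we obtain an open set of shock-free irrotational solutions to the 2D compressible Euler equations near a constant state with positive density, and shock-free steady supersonic flows in a three-dimensional half space.
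\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the following Cauchy problem in $\R^{1+2}_{t,x}$:
\begin{equation}\label{qwe}
g^{\alpha\beta}(\partial u)\partial_\alpha\partial_\beta u=0,\qquad (u,u_t)|_{t=0}=(\eps u_0,\eps u_1).
\end{equation}
The unknown is real-valued, and repeated Greek indices are summed over $0,1,2$. The coefficients are symmetric and smooth near the origin, with
\[
g^{\alpha\beta}(p)=m^{\alpha\beta}+g^{\alpha\beta\lambda}p_\lambda+O(|p|^2),\qquad (m^{\alpha\beta})=\operatorname{diag}(-1,1,1).
\]
For $\omega=(\cos\theta,\sin\theta)$, put $\wh=(-1,\omega)$ and
\[
G(\omega):=g^{\alpha\beta\lambda}\wh_\alpha\wh_\beta\wh_\lambda .
\]
The null condition is $G\equiv0$. Our subject is the opposite case, in which $G$ has no zeros. It includes John's equation $\Box u=u_tu_{tt}$ and the irrotational compressible Euler equations for a polytropic gas.

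For such equations, small compactly supported data typically lead to blowup at a time of order $\eps^{-2}$. This raises two questions. Is there any nonconstant smooth solution which exists for all $t\ge0$ and satisfies $\partial u\to0$ as $|x|\to\infty$? If so, can such solutions be stable, in the sense that they arise from an open set of data? In three space dimensions, Yu \cite{Yu} answered the first question by means of the geometric reduced system. To our knowledge, both questions have remained open in two space dimensions. We show that both have a positive answer for every equation \eqref{qwe} such that $G$ has no zeros.

\subsection{Background}
Small data blowup in the absence of the null condition goes back to John \cite{John}. For the Euler equations, see Sideris \cite{Sid} and Christodoulou \cite{Chr} in three dimensions, and Rammaha \cite{Ram} and Alinhac \cite{Al93} in two dimensions. For \eqref{qwe} with $C_c^\infty$ data, H\"ormander \cite[Section 6.5]{Hor} gave a lower bound of order $\eps^{-2}$ for the lifespan in terms of the radiation field. Alinhac \cite{Al99a,Al99b} showed that, under a nondegeneracy condition, the solution does blow up at the predicted time.

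The known global existence theorems for small data in two dimensions require the quadratic null condition. Alinhac \cite{Al01} proved global existence under the quadratic and cubic null conditions. Recently, Yu \cite{Yu26} replaced the cubic null condition by a sign condition for the equation $g^{\alpha\beta}(u)\partial_\alpha\partial_\beta u=0$ without quadratic terms. For the Euler equations, global smooth flows are known in regimes of strong expansion. Serre \cite{Ser} and Grassin \cite{Gra} treat small densities and unbounded velocities. Chen, El-Katri, Hu and Shen \cite{CEHS} treat radial supersonic outflows; see El-Katri \cite{EK} for long-time stability of radial rarefactive flows. These results do not cover decaying perturbations of a gas at rest with positive density.

The works closest to ours are three-dimensional. Yu \cite{Yu} observed that the geometric reduced system has global solutions when its data have a favorable sign, even though the null condition fails. He then constructed matching future global solutions by solving backward from infinite time. Wang \cite{Wang} obtained global solutions of the irrotational Euler equations in an exterior region under an expansion condition. Abbrescia, Speck and Yu \cite{ASY} proved global existence, to the future and to the past, for open sets of small spherically symmetric Euler data whose radiation field has a sign.

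\subsection{The geometric reduced system}
Following \cite{Yu21,Yu}, we make the ansatz $u\approx\eps r^{-1/2}U(s,q,\omega)$, where $r=|x|$ and $q$ is an optical function. In two dimensions the slow time is $s=\eps\sqrt t$. Let $\mu=\partial r/\partial q$ be the inverse density of the characteristics; the function called $\mu$ in \cite{Yu} corresponds to our $-2/\mu$. Formally, one obtains
\begin{equation}\label{red}
\partial_s(\mu^{-1}U_q)=0,\qquad \partial_s\mu=G(\omega)\,\partial_q(\mu^{-1}U_q).
\end{equation}
If $(\mu,U_{qq})|_{s=0}=(1,A)$, then $\mu=1+sG(\omega)A(q,\omega)$. Thus \eqref{red} has a global solution with $\mu>0$ exactly when $GA\geq0$. This observation is the idea that we take from \cite{Yu}.

The passage from \eqref{red} to \eqref{qwe} is where the dimension matters. In three dimensions the nonlinear coefficients have size $\eps t^{-1}$, and energy estimates lose only a factor $t^{C\eps}$. In two dimensions they start at size $\eps t^{-1/2}$. Even when $GA>0$, the system \eqref{red} predicts $\partial^2u\approx (Gt)^{-1}\wh\otimes\wh$ for $t\gg\eps^{-2}$, and no small factor is left. A direct use of the estimates in \cite{Yu} would therefore lose a fixed power of $t$. We will instead solve forward in time and use the spreading of the characteristics as a source of decay.

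\subsection{The main result}
Constants can be added to $u$, so we assume $u_0(0)=0$. For smooth data and for a function $A$ on $\R\times\mathbb S^1$, define
\begin{align*}
\|(u_0,u_1)\|_a&:=\sum_{|\alpha|\le40}\sup_{x}\lra{x}^{a+|\alpha|}\big(|\partial_x^\alpha\nabla u_0|+|\partial_x^\alpha u_1|\big),\\
[A]_b&:=\sum_{j+k\le20}\sup_{q,\theta}\lra{q}^{b+j}|\partial_q^j\partial_\theta^kA|.
\end{align*}
The numbers of derivatives are far from optimal. Let $\varphi$ solve $\Box\varphi=0$ with data $(u_0,u_1)$. If $\|(u_0,u_1)\|_a<\infty$ for some $a>0$, then by Lemma \ref{lin} the limit
\begin{equation}\label{rad}
A(q,\omega):=\lim_{\rho\to\infty}\rho^{1/2}\partial_t^2\varphi(\rho-q,\rho\omega)
\end{equation}
exists. We call it the radiation field of the data. Fix exponents
\begin{equation}\label{ab}
\frac38<a<\frac12,\qquad a+\frac12\le b<\frac{3}{6-8a}.
\end{equation}
As $a$ varies, $b$ ranges over $(7/8,3/2)$.

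\begin{defn}
Let $M\ge1$. Smooth data $(u_0,u_1)$ are \emph{$(a,b,M)$-admissible} if $\|(u_0,u_1)\|_a+[A]_b\le M$ and
\begin{equation}\label{sign}
G(\omega)A(q,\omega)\ge M^{-1}\lra{q}^{-b}\qquad\text{for all }(q,\omega)\in\R\times\mathbb S^1.
\end{equation}
\end{defn}

\begin{thm}\label{main}
Assume \eqref{ab} and fix $M\geq1$. There are $\eps_0,\delta,C>0$, depending only on $g,a,b,M$, with the following property. For all $(a,b,M)$-admissible data and all $0<\eps<\eps_0$, the problem \eqref{qwe} has a smooth solution for all $t\ge0$. Moreover, with $\tau=1+t+|x|$, the following hold.
\begin{enumerate}
\item[(i)] We have
\[
|\partial u|\le C\eps\tau^{-a},\qquad |\partial^2u|\le\frac{C\eps}{\tau^{1/2}(1+\eps\tau^{1/2})}.
\]
\item[(ii)] For each $t\geq 0$ there is a diffeomorphism $y\mapsto x=X(t,y)$ of $\R^2$ such that $|x-y|\le C\eps\tau^{1-a}$ and
\[
|(\partial u)(t,x)-\eps(\partial\varphi)(t,y)|\le C\eps^{3/2}\tau^{-(1+\delta)/2}.
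\]
\item[(iii)] For each fixed $(q,\omega)$,
\[
\lim_{t\to\infty}t\,(\partial_\alpha\partial_\beta u)\big(t,X(t,(t+q)\omega)\big)=\frac{\wh_\alpha\wh_\beta}{G(\omega)}.
\]
\end{enumerate}
\end{thm}

\begin{rmk}\label{open}
Admissibility is stable. Let $b\neq1$. By Lemma \ref{lin}(b), adding to $(a,b,M)$-admissible data any pair that is small in $\|\cdot\|_{b-1/2}$ gives $(a,b,2M)$-admissible data. In particular, for $b=a+1/2$, the data which are admissible for some $M$ form an open convex cone for the norm $\|\cdot\|_a$, and $\eps_0$ is locally uniform on this cone.
\end{rmk}

\begin{rmk}\label{exist}
Admissible data exist whenever $G$ has no zeros. By Lemma \ref{inv}, every symbol of order $-b$ with $b\neq1$ is a radiation field, so we may take $A=\lra q^{-b}/G$. If $1<b<3/2$, the resulting data satisfy
\[
|\partial_x^\alpha(\nabla u_0,u_1)|\lesssim\lra x^{-1/2-|\alpha|}.
\]
By linearity, any $C_c^\infty$ data become admissible after we add a large multiple of this pair. The exponent $1/2$ cannot be improved within the sign condition. Indeed, if $\|(u_0,u_1)\|_{a'}<\infty$ for some $a'>1/2$, then $\int_\R A\,dq=0$ by Lemma \ref{lin}(b).
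\end{rmk}

\begin{rmk}
A free wave with $A\ne0$ has second derivatives of size $t^{-1/2}$. By (iii), our solutions decay faster, and the limit depends neither on $\eps$ nor on the data. The limit is the slope of the cylindrical N-wave in the formal theory of Landau and Whitham \cite{Whi}. Here it appears without the two shocks of the N-wave.
\end{rmk}

\begin{rmk}
We make no claim about negative times, and we do not prove blowup when $GA$ is negative somewhere. The range \eqref{ab} comes from our method.
\end{rmk}

We now describe the proof. In Section \ref{s4} we introduce coordinates $(t,y)$ in which $q=|y|-t$ is an approximate optical function, and we build an approximate solution $\ua$ from \eqref{red}. The main structural fact is Proposition \ref{linop}. If $P$ is the operator linearized at $\ua$, then $\mu P$ equals the flat wave operator in $(t,y)$, up to errors which gain a power of $t$. The terms of size $t^{-1}$ cancel. We can therefore commute with the Minkowski vector fields of the coordinates $(t,y)$.

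The energy estimate of Section \ref{s5} is carried out in the physical coordinates $(t,x)$. There the leading term of size $t^{-1}$ does not cancel, but \eqref{sign} gives it a good sign. The Klainerman--Sobolev inequality, transported back to $(t,x)$, then shows that each derivative of $v=u-\ua$ gains a factor $w^{-1}$, where $w=\mu\lra q$. For instance, when $b\le1$ we have $w\gtrsim1+\eps\sqrt t$, and the linear rate $t^{-1/2}$ for $\partial^2v$ improves to roughly $t^{-1/2}(1+\eps\sqrt t)^{-3/2}$. This rate is integrable. In Section \ref{s6} it allows us to close a continuity argument without any null structure.

Several of our tools are borrowed. Correcting a linear wave by moving its characteristics is classical \cite{Whi}, as is the good sign of a rarefaction in $L^2$ estimates. The function $\mu$ is an approximate version of Christodoulou's inverse foliation density \cite{Chr}. The ghost weight is due to Alinhac \cite{Al01}, and weights built from an approximate optical function appear in \cite{Lin,Yu}. Truncating the error of $\ua$ before solving for $v$ is adapted from \cite{Yu}.

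\subsection{Examples}
For $\Box u=u_tu_{tt}$ we have $G\equiv1$, so Theorem \ref{main} applies directly. Next, consider the compressible Euler equations
\begin{equation}\label{euler}
\varrho_t+\nabla\cdot(\varrho V)=0,\qquad \varrho(V_t+V\cdot\nabla V)+\nabla p(\varrho)=0.
\end{equation}
Let $p$ be smooth near a density $\bar\varrho>0$, and choose units so that $p'(\bar\varrho)=1$. Assume that $G_0:=2+\bar\varrho p''(\bar\varrho)\ne0$. For a polytropic gas, $G_0=\gamma+1$.

\begin{cor}\label{cor1}
Let $(u_0,-\varrho_0)$ be $(a,b,M)$-admissible for $G\equiv G_0$. If $\eps$ is small, then the data $(\varrho,V)|_{t=0}=(\bar\varrho(1+\eps\varrho_0),\eps\nabla u_0)$ launch a smooth solution of \eqref{euler} on $[0,\infty)\times\R^2$. It satisfies
\[
|\varrho-\bar\varrho|+|V|\lesssim\eps\tau^{-a},\qquad |\nabla\varrho|+|\nabla V|\lesssim\eps\tau^{-1/2}(1+\eps\tau^{1/2})^{-1}.
\]
\end{cor}

\begin{cor}\label{cor2}
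Fix a Mach number $\mathcal M>1$. There is an open set of data on $\{x_3=0\}$, arbitrarily close to the uniform stream $(\bar\varrho,(0,0,\mathcal M))$, which generate smooth steady irrotational supersonic solutions of \eqref{euler} in $\{x_3\ge0\}\subset\R^3$. These flows are nonuniform and converge to the uniform stream at infinity.
\end{cor}

Both corollaries are proved in Section \ref{s8}.

\section{Preliminaries}

\subsection{Notation}
Dividing \eqref{qwe} by $-g^{00}$ does not change $G$, so we assume $g^{00}\equiv-1$. Implicit constants may depend on $g,a,b,M$, but never on $\eps$. We always take $\eps$ sufficiently small. Set
\[
\nu=\min\{1,1/b\},\quad \eta=2a-1+\frac\nu2,\quad \delta=2a-\frac32+\frac{3\nu}4,\quad \sigma=1-2a+\frac\delta2 .
\]
The condition \eqref{ab} gives $\delta>0$. One checks that $\delta<\eta<a$, that $\delta,\sigma\in(0,1/4)$, and that
\begin{equation}\label{par}
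2\eta+\frac\nu2=1+2\delta,\qquad 2a+\sigma=1+\frac\delta2,\qquad \frac{3\nu}2-2\sigma=1+\delta .
\end{equation}

In Sections 2--7, $\partial_\alpha$ and $\Box$ refer to coordinates $(t,y)$. Derivatives in the physical coordinates $(t,x)$ are denoted by $D_\alpha$. We write
\[
\rho=|y|,\quad \omega=y/\rho=(\cos\theta,\sin\theta),\quad \omega^\perp=(-\sin\theta,\cos\theta),\quad q=\rho-t,
\]
and $T=(1+t^2+\rho^2)^{1/2}$. The coordinate vector fields of $(t,q,\theta)$ are $L=\partial_t+\partial_\rho$, $\partial_q=\partial_\rho$ and $\Omega=\partial_\theta$. Put $\bp_0=L$ and $\bp_i=\rho^{-1}\omega_i^\perp\Omega$. Then $\partial_\alpha=\wh_\alpha\partial_q+\bp_\alpha$, and
\begin{equation}\label{box}
\Box=(2L+\rho^{-1})\partial_q+\overline\Box,\qquad \overline\Box:=m^{\alpha\beta}\bp_\alpha\bp_\beta=-L^2+\rho^{-2}\Omega^2 .
\end{equation}
We use two wave zones,
\[
\D=\{t\ge1,\ |q|\le t/2\},\qquad \D_0=\{t>2,\ |q|<t/4\}.
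\]
In $\D$ we have $t\sim\rho\sim T$. Outside $\D_0$ we have $\lra q\sim T$.

\subsection{Commuting vector fields}
Let $Z$ denote any of $\partial_\alpha$, $\Omega$, $S=t\partial_t+\rho\partial_\rho$ and $\Omega_{0i}=y_i\partial_t+t\partial_i$. The commutators $[Z,Z']$ and $[Z,\partial]$ are constant linear combinations of the $Z$ and of the $\partial$, respectively. Also $\Box Z=\widehat Z\Box$, where $\widehat S=S+2$ and $\widehat Z=Z$ otherwise.

We use three standard facts; see \cite{Kla} and \cite[Sections 6.2, 6.4 and 6.5]{Hor}.
\begin{enumerate}
\item[(F1)] If $\Box\psi=0$ and the data of $\psi$ are supported in $\{|y|\le2\}$, then $|\psi|\le CT^{-1/2}\lra q^{-1/2}$. The constant is controlled by the $C^2$ norm of the data.
\item[(F2)] If $f$ is smooth and $f(t)$ has compact support, then
\[
T^{1/2}\lra q^{1/2}|f(t,y)|\lesssim\sum_{|I|\le2}\|Z^If(t)\|_{L^2(dy)}.
\]
\item[(F3)] Consider $h^{\alpha\beta}(t,x,Dv)D_\alpha D_\beta v=F(t,x,Dv)$ with smooth coefficients, $h$ close to $m$, $F(t,x,0)$ compactly supported, and zero data. It has a smooth local solution. The solution continues as long as $Dv$ stays small and $D^2v$ stays bounded. Solutions are unique in backward cones of speed $2$.
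\end{enumerate}

\subsection{A function space}
Given a positive weight $\mathfrak m$, we write $f\in\Sy(\mathfrak m)$ on a set if $|Z^If|\lesssim\mathfrak m$ there. We require this only up to a finite order. Each of the finitely many steps below loses a few derivatives, and four are needed at the end, so the derivatives in the two norms above are more than enough.

The same symbol denotes an unspecified element of the class. For example, $\Sy(\mathfrak m)Z^{1,2}$ is an operator $\sum_{1\le|I|\le2}f_IZ^I$ with $f_I\in\Sy(\mathfrak m)$. Such identities may be read separately on each of the regions under discussion. By the product and chain rules, $\Sy(\mathfrak m)\Sy(\mathfrak m')\subset\Sy(\mathfrak m\mathfrak m')$, and Taylor expansions of smooth functions hold in these classes.

In $\D$ we have the identities
\[
S=tL+q\partial_q,\qquad \Omega_{0i}=\omega_i(\rho L-q\partial_q)+t\bp_i,\qquad (t+\rho)L=S+\omega^i\Omega_{0i}.
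\]
Hence, in $\D$, the class $\Sy(\mathfrak m)$ is unchanged if the $Z$ are replaced by the three commuting fields $tL$, $\lra q\partial_q$ and $\Omega$. It also follows that
\begin{equation}\label{vf1}
\partial_q=\Sy(\lra q^{-1})Z,\qquad \bp=\Sy(T^{-1})Z\qquad\text{in }\D .
\end{equation}
Since $(t^2-\rho^2)\partial_\alpha$ is a combination of the $Z$ with coefficients linear in $(t,y)$, we have
\begin{equation}\label{vf2}
\partial=\Sy(T^{-1})Z\qquad\text{outside }\D_0 .
\end{equation}

\section{Radiation fields}

In this section we estimate linear waves with slowly decaying data, and we produce data with a prescribed radiation field. The exponents here are not restricted by \eqref{ab}.

\begin{lem}\label{lin}
Let $0<a<1$, $a\ne1/2$, and $\|(u_0,u_1)\|_a\le1$. Then the limit \eqref{rad} exists.
\begin{enumerate}
\item[(a)] If $a<1/2$, then $\varphi\in\Sy(T^{1-a})$ and $\partial\varphi\in\Sy(T^{-a})$. In $\D$,
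\begin{equation}\label{exp}
\varphi_{qq}=\rho^{-1/2}A+\Sy(T^{-1-a}),\qquad \partial_q\partial_\lambda\varphi=\wh_\lambda\varphi_{qq}+\Sy(T^{-1-a}).
\end{equation}
\item[(b)] We have $[A]_{a+1/2}\lesssim1$. If $a>1/2$, then $\int_\R A(q,\omega)\,dq=0$ for every $\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\psi$ is as in (F1), we apply (F1) to $Z\psi$ and use \eqref{vf1} and \eqref{vf2}. This gives $|\partial\psi|\lesssim T^{-1/2}\lra q^{-3/2}$.

Decompose the data of $\varphi$ dyadically into pieces supported where $\lra y\sim\lambda$, with $\lambda=1,2,4,\dots$. Each piece generates a solution $\lambda^{1-a}\psi_\lambda(t/\lambda,y/\lambda)$, where the data of $\psi_\lambda$ are supported in $\{|y|\le2\}$ and have bounded derivatives. Therefore
\begin{equation}\label{dy}
|\partial\varphi|\lesssim\sum_\lambda\frac{\lambda^{2-a}}{(\lambda+T)^{1/2}(\lambda+|q|)^{3/2}}\lesssim
\begin{cases}T^{-a},&a<1/2,\\ T^{-1/2}\lra q^{1/2-a},&a>1/2.\end{cases}
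\end{equation}
The data of $Z^I\varphi$ satisfy the same symbol bounds, so \eqref{dy} also holds for $Z^I\varphi$. For $a<1/2$, integration from the origin gives $\varphi\in\Sy(T^{1-a})$.

Let $a<1/2$. In $\D$, set $\Phi=\rho^{1/2}\partial_t\varphi\in\Sy(T^{1/2-a})$. The wave equation for $\partial_t\varphi$ reads
\[
2L\partial_q\Phi=L^2\Phi-\rho^{-2}(\Omega^2+\tfrac14)\Phi\in\Sy(T^{-3/2-a}).
\]
Integrating along $L$ to $t=\infty$ gives $\partial_q\Phi=-A(q,\omega)+\Sy(T^{-1/2-a})$ for some function $A$. By \eqref{vf1},
\[
\partial_q\partial_\lambda\varphi=\wh_\lambda\varphi_{qq}+\Sy(T^{-1-a}),\qquad \partial_t^2\varphi=\varphi_{qq}+\Sy(T^{-1-a}).
\]
This proves \eqref{rad} and \eqref{exp}. Evaluating the first identity in \eqref{exp} and its derivatives at $t=2\lra q$ gives $[A]_{a+1/2}\lesssim1$.

If $a>1/2$, the preceding argument applies with a smaller exponent, so $\rho^{1/2}\varphi_{qq}\to A$ together with derivatives. By \eqref{dy},
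\[
\varphi_q\in\Sy(T^{-1/2}\lra q^{1/2-a}),\qquad \varphi_{qq}\in\Sy(T^{-1/2}\lra q^{-1/2-a})\qquad\text{in }\D.
\]
The second bound gives $[A]_{a+1/2}\lesssim1$. The first gives $|\int_{-Q}^QA\,dq|\lesssim\lra Q^{1/2-a}$, and we let $Q\to\infty$.
\end{proof}

\begin{lem}\label{inv}
Let $b>1/2$, $b\ne1$, and $a_*=\min\{b-1/2,1/2\}$. Suppose that $|\partial_q^j\partial_\theta^lA|\lesssim_{j,l}\lra q^{-b-j}$ for all $j,l$. Then $A$ is the radiation field of smooth data with $|\partial^\alpha(\nabla u_0,u_1)|\lesssim_\alpha\lra y^{-a_*-|\alpha|}$.
\end{lem}

\begin{proof}
Let $\mathcal If(q)=\int_0^\infty f(q-p)p^{-1/2}dp$, and set $k=(\sqrt2\pi)^{-1}\mathcal IA$. The operator $\mathcal I$ commutes with $\partial_q$ and $\partial_\theta$, and $q\partial_q\mathcal I=\mathcal I(q\partial_q+\frac12)$. Moreover, $\mathcal I(\lra\cdot^{-b})\lesssim\lra q^{-a_*}$. Hence $|\partial_q^j\partial_\theta^lk|\lesssim\lra q^{-a_*-j}$. Define a superposition of plane waves by
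\[
\varphi(t,y)=\int_{-\pi}^\pi\int_0^{\rho\cos\vartheta-t}k(p,\theta+\vartheta)\,dp\,d\vartheta .
\]
This is a smooth solution of $\Box\varphi=0$. At $t=0$, the fields $\rho\partial_\rho$ and $\Omega$ act on the integrand as $p\partial_p$ and $\partial_\theta$. Since $\int\lra{\rho\cos\vartheta}^{-a_*}d\vartheta\lesssim\lra\rho^{-a_*}$, the data satisfy the stated bounds.

Finally, substitute $\vartheta=z/\sqrt\rho$ and use dominated convergence:
\begin{align*}
\rho^{1/2}\partial_t^2\varphi(\rho-q,\rho\omega)&=\rho^{1/2}\int_{-\pi}^\pi k_q\big(q-\rho(1-\cos\vartheta),\theta+\vartheta\big)d\vartheta\\
&\longrightarrow\int_\R k_q(q-z^2/2,\theta)\,dz=\sqrt2\,\mathcal Ik_q .
\end{align*}
By Fubini's theorem, $\mathcal I^2A_q=\pi\int_{-\infty}^qA_q=\pi A$. So the limit is $A$.
\end{proof}

\section{Construction of an approximate solution}\label{s4}

From now on the data are $(a,b,M)$-admissible. We first define the coordinate change, and then construct $\ua$ and compute the operator linearized at $\ua$.

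\subsection{Setup}
Fix a cutoff $\chi=\chi_1(t)\chi_2(q/t)$ with $0\le\chi\le1$. It equals $1$ on $\D_0$ and is supported in $\{t\ge3/2,\ |q|\le t/3\}$. In the coordinates $(t,q,\theta)$ on $\D$, define
\[
\Gamma=\tfrac12g^{\alpha\beta\lambda}\wh_\alpha\wh_\beta\partial_\lambda\varphi,\qquad \zeta(t,q,\theta)=\int_0^t(\chi\Gamma)(t',q,\theta)\,dt' .
\]
Both $\chi\Gamma$ and $\zeta$ are extended by zero outside $\D$, and the extensions are smooth. By Lemma \ref{lin}, $\Gamma\in\Sy(T^{-a})$ and
\begin{equation}\label{Gam}
\partial_q\Gamma=\tfrac12G\varphi_{qq}+\Sy(T^{-1-a})=\tfrac12\rho^{-1/2}GA+\Sy(T^{-1-a}).
\end{equation}
Set
\[
r=\rho+\eps\zeta,\qquad x=X(t,y)=r\omega,\qquad \mu=\partial_qr=1+\eps\zeta_q,\qquad w=\mu\lra q .
\]

\begin{lem}\label{mu}
We have $\zeta\in\Sy(T^{1-a})$ and $\zeta_q\in\Sy(T^{1/2}\lra q^{-b}+\lra q^{-a})$. Moreover,
\begin{gather}
\mu\sim1+\eps T^{1/2}\lra q^{-b},\qquad \mu^{p}\in\Sy(\mu^p)\ \ (p\in\R),\qquad \mu-1\in\Sy(\eps T^{1-a}\lra q^{-1}),\label{mu1}\\
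(1+\eps T^{1/2})^\nu\lesssim w\lesssim T,\qquad \eps w^{-1}\lesssim T^{-\nu/2}.\label{mu2}
\end{gather}
The map $X(t,\cdot)$ is a diffeomorphism of $\R^2$, with $dx\sim\mu\,dy$ and $T\sim1+t+|x|$. For fixed $(q,\theta)$, we have $t^{-1/2}\mu\to\eps GA$ as $t\to\infty$.
\end{lem}

\begin{proof}
The fields $\lra q\partial_q$ and $\Omega$ pass under the integral defining $\zeta$, and $L\zeta=\chi\Gamma$. Hence $\zeta\in\Sy(T^{1-a})$. The integrand vanishes unless $t'\gtrsim\lra q$, and $\partial_q\chi\in\Sy(T^{-1})$. So \eqref{Gam} gives
\begin{equation}\label{zq}
\zeta_q=\tfrac12GA\int_0^t\chi\cdot(t'+q)^{-1/2}dt'+\Sy(\lra q^{-a})\qquad\text{in }\D .
\end{equation}
Together with $[A]_b\le M$, this proves the upper bounds for $\zeta_q$.

The integral in \eqref{zq} is at least $cT^{1/2}-C\lra q^{1/2}$. Using \eqref{sign} and $b-1/2\ge a$, we get
\[
\zeta_q\ge cT^{1/2}\lra q^{-b}-C\lra q^{-a}.
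\]
This also holds outside $\D$, where $\zeta=0$ and $\lra q\sim T$. The claims in \eqref{mu1} follow.

We now have $w\sim\lra q+\eps T^{1/2}\lra q^{1-b}\lesssim T$. If $b\le1$, the lower bound in \eqref{mu2} is immediate. If $b>1$, it follows from $w\gtrsim1$ and
\[
w\gtrsim\lra q^{1-\nu}\big(\eps T^{1/2}\lra q^{1-b}\big)^\nu=(\eps T^{1/2})^\nu .
\]
The last bound in \eqref{mu2} holds because $\eps\le\eps^\nu$.

Finally, $\partial_\rho r=\mu\gtrsim1$, $r=\rho$ outside $\D$, and $r/\rho=1+\Sy(\eps T^{-a})$. This gives the statements about $X$. The limit of $t^{-1/2}\mu$ follows from \eqref{zq}.
\end{proof}

\subsection{The physical derivatives}
For $y\ne0$, put
\[
D_r=\mu^{-1}\partial_q,\qquad e_0=L,\qquad e_i=r^{-1}\omega_i^\perp\Omega,\qquad n_\alpha=\wh_\alpha-\eps e_\alpha\zeta .
\]
By testing on the functions $t,r,\theta$, we find
\begin{equation}\label{frame}
D_\alpha=n_\alpha D_r+e_\alpha,\qquad D_r=\omega^iD_i,\qquad D_\alpha q=\mu^{-1}n_\alpha .
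\end{equation}
Outside $\D$ we have $D=\partial$. Lemma \ref{mu} and \eqref{vf1} give
\begin{gather}
n=\wh+\Sy(\eps T^{-a}),\qquad e_\alpha=\bp_\alpha+\Sy(\eps T^{-1-a})Z\qquad\text{in }\D,\label{ne}\\
\mu=1+\Sy(\eps T^{-a}),\qquad D_\alpha=\partial_\alpha+\Sy(\eps T^{-a})\partial\qquad\text{outside }\D_0.\label{out}
\end{gather}

\begin{lem}\label{com}
We have $D=\Sy(w^{-1})Z$ and $[Z,D]=\Sy(1)D$. For every function $\psi$,
\begin{equation}\label{Zpsi}
|\bp\psi|\lesssim|D\psi|,\qquad |Z\psi|\lesssim w|D\psi|+T|\bp\psi| .
\end{equation}
\end{lem}

\begin{proof}
Outside $\D$ these claims are immediate from $D=\partial$ and $w\sim T$. In $\D$, the first claim follows from \eqref{frame}, \eqref{vf1} and $w\lesssim T$. We obtain \eqref{Zpsi} from \eqref{frame} and $\lra q\partial_q=wD_r$.

For the commutator, consider the three families
\[
\{D_\alpha\},\qquad \{D_r,\bp_\alpha\},\qquad \{\mu^{-1}\partial_\alpha,\ T^{-1}Z\}.
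\]
They have the same span over $\Sy(1)$. For the first two this is \eqref{frame}. For the last two, use \eqref{vf1} together with
\[
\mu^{-1}\partial_\alpha=\wh_\alpha D_r+\mu^{-1}\bp_\alpha,\qquad T^{-1}\lra q\partial_q=(w/T)D_r,\qquad w/T\in\Sy(1).
\]
The span of the third family is stable under commutation with $Z$, because $\mu^{-1}\in\Sy(\mu^{-1})$.
\end{proof}

We also need a formula for second derivatives. Write $D_\alpha D_\beta=n_\alpha D_rD_\beta+e_\alpha D_\beta$ and commute $D_r$ with $D_\beta$. This gives
\begin{equation}\label{DD}
D_\alpha D_\beta=n_\alpha n_\beta D_r^2+(n_\alpha e_\beta+n_\beta e_\alpha)D_r+(e_\alpha n_\beta)D_r+e_\alpha e_\beta+n_\alpha[D_r,D_\beta].
\end{equation}
Here $[D_r,D_0]=0$ and $[D_r,D_i]=-r^{-1}(e_i-\eps(e_i\zeta)D_r)$. Note that
\[
m^{\alpha\beta}\wh_\alpha e_\beta=L,\qquad m^{\alpha\beta}\bp_\alpha\wh_\beta=\rho^{-1},\qquad m^{\alpha\beta}\wh_\alpha[D_r,D_\beta]=0 .
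\]
Let $\bg=m+\Sy(\eps T^{-a})$ be any symmetric matrix. Contracting \eqref{DD} with $\bg$ and using \eqref{ne}, we obtain in $\D$
\begin{equation}\label{gDD}
\begin{aligned}
\bg^{\alpha\beta}D_\alpha D_\beta={}&\bg(n,n)D_r^2+(2L+\rho^{-1})D_r+\overline\Box\\
&+\Sy(\eps T^{-1-a})Z^{\le1}D_r+\Sy(\eps T^{-2-a})Z^{1,2}.
\end{aligned}
\end{equation}

\subsection{An approximate solution}
Define
\[
\ua=\eps\varphi+\eps^2\varphi_2,\qquad \varphi_2=\chi\int_0^q(\zeta_q\varphi_q)(t,q',\theta)\,dq' .
\]
For $t\le1$ we have $x=y$ and $\ua=\eps\varphi$. The correction $\varphi_2$ is chosen so that
\begin{equation}\label{Dr}
D_r\ua=\eps\varphi_q\qquad\text{in }\D_0 .
\end{equation}
This is the counterpart of the first equation in \eqref{red}, and \eqref{zq} is the counterpart of the second. Set
\[
\bg=g(D\ua),\qquad \mathcal E=\bg^{\alpha\beta}D_\alpha D_\beta\ua,\qquad
\Theta=\begin{cases}\eps\mu^{-1}\varphi_{qq}&\text{in }\D_0,\\0&\text{outside }\D_0.\end{cases}
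\]
By \eqref{exp}, \eqref{mu1} and \eqref{sign},
\begin{equation}\label{Th}
\Theta\in\Sy(T^{-1})\cap\Sy(\eps T^{-a}w^{-1}),\qquad G\Theta\ge-C\eps T^{-1-a}.
\end{equation}

\begin{prop}\label{app}
Everywhere in $\{t\geq0\}$ we have
\begin{align}
D_\alpha\ua&=\eps\partial_\alpha\varphi+\Sy(\eps^2T^{-2a}),\label{a1}\\
D_\alpha D_\beta\ua&=\Theta\,\wh_\alpha\wh_\beta+\Sy(\eps T^{-1-a}),\label{a2}\\
\mathcal E&\in\Sy(\eps^2T^{-1-2a}).\label{a3}
\end{align}
In $\D_0$ we also have $\bg(n,n)\in\Sy(\eps^2T^{-2a})$.
\end{prop}

\begin{proof}
The integrand in $\varphi_2$ belongs to $\Sy(T^{1/2-a}\lra q^{-a-1/2})$, and $a+1/2<1$. The fields $tL$ and $\Omega$ pass under the integral, while $\partial_q$ removes it. Hence $\varphi_2\in\Sy(T^{1-2a})$.

Outside $\D_0$, \eqref{vf2} and \eqref{out} give \eqref{a1} and $D^2\ua=\eps\partial^2\varphi+\Sy(\eps^2T^{-1-2a})$. Then \eqref{a2} and \eqref{a3} follow from $\partial^2\varphi\in\Sy(T^{-1-a})$ and $\Box\varphi=0$.

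Now we work in $\D_0$. By \eqref{frame}, \eqref{ne} and \eqref{Dr},
\[
D_\alpha\ua=\eps n_\alpha\varphi_q+e_\alpha\ua=\eps(\wh_\alpha\varphi_q+\bp_\alpha\varphi)+\Sy(\eps^2T^{-2a}),
\]
which is \eqref{a1}. Next apply \eqref{DD} to $\ua$. We have $D_r^2\ua=\Theta$, and all the other terms lie in $\Sy(\eps T^{-1-a})$. Since $\Theta\in\Sy(T^{-1})$, we may replace $n$ by $\wh$. This proves \eqref{a2}.

By \eqref{a1}, $\bg^{\alpha\beta}=m^{\alpha\beta}+\eps g^{\alpha\beta\lambda}\partial_\lambda\varphi+\Sy(\eps^2T^{-2a})$. Since $L\zeta=\Gamma$ in $\D_0$,
\[
\bg(n,n)=-2\eps L\zeta+2\eps\Gamma+\Sy(\eps^2T^{-2a})=\Sy(\eps^2T^{-2a}).
\]
Finally, \eqref{gDD} and \eqref{Dr} give
\[
\mathcal E=\bg(n,n)\Theta+\eps\big[(2L+\rho^{-1})\varphi_q+\overline\Box\varphi\big]+\Sy(\eps^2T^{-1-2a}).
\]
The bracket is $\Box\varphi=0$, and $\Theta\in\Sy(T^{-1})$. This proves \eqref{a3}.
\end{proof}

\subsection{The linearized operator}
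The linearization of \eqref{qwe} at $\ua$ is
\[
P=\bg^{\alpha\beta}D_\alpha D_\beta+B^\lambda D_\lambda,\qquad B^\lambda=(\partial_{p_\lambda}g^{\alpha\beta})(D\ua)\,D_\alpha D_\beta\ua .
\]
By \eqref{a2} and \eqref{Th},
\begin{equation}\label{B}
B^\lambda=\Theta\,g^{\alpha\beta\lambda}\wh_\alpha\wh_\beta+\Sy(\eps T^{-1-a}).
\end{equation}

\begin{prop}\label{linop}
We have $\mu P=\Box+\mathcal R$, where $\mathcal R=\Sy(\eps T^{-1-\eta}\lra q^{-1})Z^{1,2}$.
\end{prop}

\begin{proof}
Write $\equiv$ for equality modulo operators of the form $\mathcal R$. Since $\eta<a$, operators of the form $\Sy(\eps T^{-1-a}\lra q^{-1})Z^{1,2}$ are negligible. Outside $\D_0$ the claim follows from \eqref{vf2}, \eqref{out} and \eqref{B}.

In $\D_0$, multiply \eqref{gDD} by $\mu$. The first term becomes
\[
\bg(n,n)\,\partial_q\mu^{-1}\partial_q=\Sy(\eps^2T^{-2a}w^{-1}\lra q^{-1})Z^{1,2}\equiv0,
\]
because \eqref{mu2} gives $\eps T^{-2a}w^{-1}\lesssim T^{-2a-\nu/2}=T^{-1-\eta}$. The last bound in \eqref{mu1} gives $\mu\overline\Box\equiv\overline\Box$. The two error terms in \eqref{gDD} are negligible, since $\mu\in\Sy(\mu)$ and $\mu\lesssim T/\lra q$. Also,
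\[
\mu(2L+\rho^{-1})D_r=(2L+\rho^{-1})\partial_q-2(L\mu)D_r .
\]
By \eqref{box}, we conclude that $\mu\bg^{\alpha\beta}D_\alpha D_\beta\equiv\Box-2(L\mu)D_r$.

For the first order part, \eqref{B} and \eqref{Th} give $\mu B\in\Sy(\eps T^{-a}\lra q^{-1})$, so $\mu B^\lambda e_\lambda\equiv0$. They also give $B^\lambda n_\lambda=G\Theta+\Sy(\eps T^{-1-a})$. Hence
\[
\mu B^\lambda D_\lambda\equiv G\Theta\,\partial_q=\eps G\varphi_{qq}D_r .
\]
By \eqref{Gam}, $2L\mu=2\eps\partial_q\Gamma=\eps G\varphi_{qq}+\Sy(\eps T^{-1-a})$. So the two multiples of $D_r$ cancel.
\end{proof}

\section{Energy estimates}\label{s5}

Let $v$ be a smooth function with $|Dv|\le\eps$. Define
\[
h=g(D\ua+Dv),\qquad \widetilde P=h^{\alpha\beta}D_\alpha D_\beta+B^\lambda D_\lambda,\qquad \Lambda(t)=\sup_x\big(|D^2v|+w^{-1}|Dv|\big).
\]
For a function $\psi$, write $\psi_\alpha=D_\alpha\psi$ and
\[
J^\alpha[\psi]=-2h^{\alpha\beta}\psi_\beta\psi_0+\delta_0^\alpha h^{\beta\gamma}\psi_\beta\psi_\gamma .
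\]
Then $J^0=\psi_0^2+h^{ij}\psi_i\psi_j\sim|D\psi|^2$. We use the Lipschitz weight
\[
\varpi=(1+2t+r)^{-2\sigma}\exp\Big(\int_0^q\lra p^{-1-\delta}dp\Big)\sim T^{-2\sigma}.
\]
By \eqref{mu2} and \eqref{par}, $\eps^2T^{-2\eta}\lra q^\delta w^{-1}\lesssim\eps T^{-1-\delta}$. So for all $\kappa>0$ and $\xi_1,\xi_2\geq0$,
\begin{equation}\label{young}
\frac{\eps T^{-\eta}}{w}\,\xi_1\xi_2\le\frac{\kappa\,\xi_1^2}{w\lra q^\delta}+C_\kappa\,\eps T^{-1-\delta}\xi_2^2 .
\end{equation}

\begin{prop}\label{en}
Let $\psi$ be smooth, with bounded spatial support on bounded time intervals. There is $c>0$ such that
\begin{align*}
\frac d{dt}\int\varpi J^0\,dx+c\int\frac{\varpi|\bp\psi|^2}{w\lra q^\delta}\,dx
\le{}&2\int\varpi|\widetilde P\psi||D\psi|\,dx\\
&+C\big(\eps\lra t^{-1-\delta}+\Lambda(t)\big)\int\varpi J^0\,dx .
\end{align*}
\end{prop}

\begin{proof}
A direct computation gives
\[
D_\alpha(\varpi J^\alpha)=-2\varpi\psi_0\widetilde P\psi+\varpi\mathcal K+(D_\alpha\varpi)J^\alpha,
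\]
where
\[
\mathcal K=2\psi_0B^\lambda\psi_\lambda-2(D_\alpha h^{\alpha\beta})\psi_\beta\psi_0+(D_0h^{\alpha\beta})\psi_\alpha\psi_\beta .
\]

We first estimate $\mathcal K$. By \eqref{a2} and $|\Theta|\lesssim T^{-1}\lesssim w^{-1}$,
\[
D_\gamma h^{\alpha\beta}=\Theta\,g^{\alpha\beta\lambda}\wh_\lambda\wh_\gamma+O(\eps T^{-1-a}+\Lambda).
\]
In $\D_0$ we have $\psi_\alpha=\wh_\alpha D_r\psi+O(|\bp\psi|+\eps T^{-a}|D\psi|)$. Using \eqref{B}, we find that the three terms of $\mathcal K$ contribute $-2$, $2$ and $-1$ times $G\Theta(D_r\psi)^2$. Thus
\[
\mathcal K=-G\Theta(D_r\psi)^2+O\big(|\Theta||\bp\psi||D\psi|+(\eps T^{-1-a}+\Lambda)|D\psi|^2\big).
\]
By \eqref{Th} and \eqref{young}, for every $\kappa>0$,
\begin{equation}\label{K}
\mathcal K\le\frac{\kappa|\bp\psi|^2}{w\lra q^\delta}+C_\kappa(\eps T^{-1-\delta}+\Lambda)|D\psi|^2 .
\end{equation}

We turn to the weight. Since $h$ is close to $m$, we have $2J^0+\omega_iJ^i\ge0$. So the factor $(1+2t+r)^{-2\sigma}$ contributes a nonpositive term. By \eqref{frame},
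\[
(D_\alpha\varpi)J^\alpha\le\varpi\,w^{-1}\lra q^{-\delta}\,n_\alpha J^\alpha .
\]
Write $\psi_\alpha=(\psi_0/n_0)n_\alpha+Y_\alpha$. Then $Y_0=0$ and $Y_i=e_i\psi-(n_i/n_0)L\psi$. Since $\omega^ie_i=0$ and $\omega^in_i=1$, we have $\omega^iY_i=-L\psi/n_0$. Hence $|Y|\sim|\bp\psi|$. Substituting in $J$, we get
\[
n_\alpha J^\alpha=n_0\big(h^{ij}Y_iY_j-(\psi_0/n_0)^2h(n,n)\big)\le-c|\bp\psi|^2+C|h(n,n)||D\psi|^2,
\]
because $n_0=-1+O(\eps)$.

In $\D_0$, Proposition \ref{app} and \eqref{mu2} give $w^{-1}|\bg(n,n)|\lesssim\eps T^{-1-\eta}$. Outside $\D_0$ the same bound holds because $|\bg(n,n)|\lesssim\eps T^{-a}$ and $w\sim T$. Therefore
\[
w^{-1}|h(n,n)|\lesssim\eps T^{-1-\eta}+\Lambda .
\]
To finish, we choose $\kappa$ small in \eqref{K} and integrate in $x$.
\end{proof}

\section{Continuity argument}\label{s6}

\subsection{Setup}
Fix a smooth function $\chi_0$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $R\ge1$, let $\chi_R=\chi_0(T/R)$. Then $\chi_R\in\Sy(1)$ uniformly in $R$. With $h=g(D\ua+Dv)$ and $H=h-\bg$, consider
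\begin{equation}\label{veq}
h^{\alpha\beta}D_\alpha D_\beta v+H^{\alpha\beta}D_\alpha D_\beta\ua=-\chi_R\mathcal E,\qquad (v,v_t)|_{t=0}=(0,0).
\end{equation}
Where $\chi_R=1$, the function $\ua+v$ solves the equation in \eqref{qwe}. By (F3), \eqref{veq} has a smooth local solution, with bounded spatial support on bounded time intervals. Set
\[
|Dv|_k=\sum_{|I|\le k}|DZ^Iv|,\qquad |\bp v|_k=\sum_{|I|\le k}|\bp Z^Iv|,\qquad E(t)=\big\|T^{-\sigma}|Dv|_4\big\|_{L^2(dx)} .
\]

\begin{prop}\label{boot}
There are $\eps_0$ and $C_*$, independent of $R$, such that for $0<\eps<\eps_0$ the solution of \eqref{veq} exists for all $t\ge0$ and satisfies $E(t)\le C_*\eps^2$.
\end{prop}

We first check that $E(0)\lesssim\eps^2$. Near $t=0$ we have $D=\partial$, and \eqref{veq} reads
\[
v_{tt}=2h^{0i}\partial_iv_t+h^{ij}\partial_i\partial_jv+\eps H^{\alpha\beta}\partial_\alpha\partial_\beta\varphi+\chi_R\mathcal E .
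\]
Using \eqref{a3} and induction on the number of time derivatives, we get $|\partial^kv(0,x)|\lesssim\eps^2\lra x^{1-2a-k}$ for $k\le5$. Hence $|Dv|_4\lesssim\eps^2\lra x^{-2a}$ at $t=0$. By \eqref{par},
\[
E(0)\lesssim\eps^2\|\lra x^{-1-\delta/2}\|_{L^2(\R^2)}\lesssim\eps^2 .
\]

Now suppose that $E(t)\le C_*\eps^2$ on some time interval starting at $0$. The large constant $C_*$ is chosen below, and $\eps_0$ is chosen after it. Implicit constants in this section are independent of $C_*$ and $R$.

\subsection{Pointwise bounds}
Apply (F2) to $T^{-\sigma}\mu^{1/2}DZ^Iv$ with $|I|\le2$. We have $\mu^{1/2}\in\Sy(\mu^{1/2})$, $[Z,D]=\Sy(1)D$ and $dx\sim\mu\,dy$. Therefore
\begin{equation}\label{pt1}
|Dv|_2\lesssim C_*\eps^2T^{\sigma-1/2}w^{-1/2}.
\end{equation}
In particular, $|Dv|_2\le\eps$. Lemma \ref{com} gives $|D^2v|\lesssim w^{-1}|Dv|_1$. We combine \eqref{pt1} with \eqref{mu2}, \eqref{par} and the inequality $T^\sigma\le\eps^{-2\sigma}(1+\eps T^{1/2})^{2\sigma}$. This yields
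\begin{equation}\label{pt2}
|D^2v|+w^{-1}|Dv|_2\lesssim C_*\eps^{2-2\sigma}T^{-1/2}(1+\eps T^{1/2})^{-1-\delta}\le C_*\lambda(t),
\end{equation}
where $\lambda(t):=\eps^{2-2\sigma}\lra t^{-1/2}(1+\eps\sqrt t)^{-1-\delta}$. The substitution $s=\eps\sqrt t$ shows that
\begin{equation}\label{int}
\int_0^\infty\lambda(t)\,dt\lesssim\eps^{1-2\sigma}.
\end{equation}

\subsection{The commuted equation}

\begin{lem}\label{src}
For $|I|\le4$,
\[
|\widetilde PZ^Iv|\lesssim\big(\eps T^{-1-\eta}+w^{-1}|Dv|_2\big)|Dv|_4+\eps T^{-\eta}w^{-1}|\bp v|_4+\eps^2T^{-1-2a}.
\]
\end{lem}

\begin{proof}
Rewrite \eqref{veq} as $Pv=-F$, where
\begin{gather*}
F=H^{\alpha\beta}D_\alpha D_\beta v+Q+\chi_R\mathcal E,\\
Q=\big(H^{\alpha\beta}-(\partial_{p_\lambda}g^{\alpha\beta})(D\ua)D_\lambda v\big)D_\alpha D_\beta\ua .
\end{gather*}
Proposition \ref{linop} and the identity $\Box Z^I=\widehat Z^I\Box$ give
\[
\mu PZ^Iv=-\widehat Z^I(\mu F)+(\mathcal RZ^I-\widehat Z^I\mathcal R)v .
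\]
Since $\mu\in\Sy(\mu)$ and $\widetilde P=P+H^{\alpha\beta}D_\alpha D_\beta$, it follows that
\begin{equation}\label{comm}
\begin{aligned}
\widetilde PZ^Iv={}&\big(H^{\alpha\beta}D_\alpha D_\beta Z^Iv-Z^IF\big)+\sum_{|J|<|I|}\Sy(1)Z^JF\\
&+\mu^{-1}(\mathcal RZ^I-\widehat Z^I\mathcal R)v .
\end{aligned}
\end{equation}

In the last term, the derivatives of order $|I|+2$ cancel, and no undifferentiated $v$ appears. By \eqref{Zpsi}, this term is bounded by
\[
C\eps T^{-1-\eta}w^{-1}\sum_{1\le|J|\le5}|Z^Jv|\lesssim\eps T^{-1-\eta}|Dv|_4+\eps T^{-\eta}w^{-1}|\bp v|_4 .
\]
The contribution of $\chi_R\mathcal E$ is $O(\eps^2T^{-1-2a})$ by \eqref{a3}.

It remains to treat the nonlinear terms. When at most four vector fields are distributed over a product, at most one factor receives more than two. Since $|Dv|_2\le1$ and $D^2\ua\in\Sy(T^{-1})$, the chain rule and Lemma \ref{com} give, for $|J|\le4$,
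\[
|Z^JH|\lesssim|Dv|_{|J|},\qquad |Z^JQ|\lesssim w^{-1}|Dv|_2|Dv|_4 .
\]
Lemma \ref{com} also gives
\[
|Z^KD^2v|\lesssim w^{-1}|Dv|_{|K|+1},\qquad |[Z^I,D_\alpha D_\beta]v|\lesssim w^{-1}|Dv|_{|I|} .
\]
Apart from $H^{\alpha\beta}[Z^I,D_\alpha D_\beta]v$, the terms in \eqref{comm} which come from $HD^2v$ are bounded by products $|Z^JH||Z^KD^2v|$ with $|J|+|K|\le4$ and $|K|\le3$. In each product, either $|J|\le2$ or $|K|\le1$. So all of these terms are $O(w^{-1}|Dv|_2|Dv|_4)$.
\end{proof}

\subsection{Improving the energy estimate}
Let
\[
\mathsf E(t)=\sum_{|I|\le4}\int\varpi J^0[Z^Iv]\,dx\sim E(t)^2 .
\]
Apply Proposition \ref{en} to each $Z^Iv$, sum over $|I|\le4$, and insert Lemma \ref{src}. By \eqref{young}, the term $\eps T^{-\eta}w^{-1}|\bp v|_4|Dv|_4$ is absorbed by the positive term on the left side, at the cost of $C\eps\lra t^{-1-\delta}\mathsf E$. By \eqref{par},
\[
\|T^{-\sigma}T^{-1-2a}\|_{L^2(dx)}\lesssim\lra t^{-2a-\sigma}=\lra t^{-1-\delta/2}.
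\]
Using \eqref{pt2}, we arrive at
\[
\mathsf E'(t)\le C\big(\eps\lra t^{-1-\delta}+C_*\lambda(t)\big)\mathsf E(t)+C\eps^2\lra t^{-1-\delta/2}\mathsf E(t)^{1/2}.
\]
Gronwall's inequality, \eqref{int} and the bound for $E(0)$ now give
\[
E(t)\le C_1\eps^2\exp\big(C\eps+CC_*\eps^{1-2\sigma}\big),
\]
where $C_1$ is independent of $C_*$, $R$ and $\eps$. Take $C_*=4C_1$. Since $\sigma<1/4$, we can then choose $\eps_0$ so that the exponential is at most $2$. This improves the bound to $E(t)\le C_*\eps^2/2$.

By continuity, the bound holds on the whole interval of existence. By \eqref{pt1}, \eqref{pt2} and (F3), that interval is $[0,\infty)$. This proves Proposition \ref{boot}.

\section{Limit as $R\to\infty$}

We now complete the proof of Theorem \ref{main}. Let $v^R$ be the solution given by Proposition \ref{boot}. There is $c>0$ such that $\chi_R=1$ in the cone $\{t\ge0,\ |x|+2t\le cR\}$ for all large $R$. By (F3), $v^{R'}=v^R$ in this cone whenever $R'\ge R$.

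Thus $v^R$ is eventually independent of $R$ on each compact set. The limit $v$ is smooth and satisfies \eqref{pt1} and \eqref{pt2}. The function $u=\ua+v$ solves \eqref{qwe} for all $t\ge0$. It has the correct data because $\ua=\eps\varphi$ for $t\le1$.

Recall that $T\sim\tau$ and $|x-y|=\eps|\zeta|\lesssim\eps T^{1-a}$. By \eqref{par}, $\sigma-\nu/4\le-\delta/2$. So \eqref{pt1} and \eqref{mu2} give
\[
|Dv|\lesssim\eps^{2-\nu/2}T^{\sigma-1/2-\nu/4}\le\eps^{3/2}T^{-(1+\delta)/2}.
\]
Together with \eqref{a1} and $2a>(1+\delta)/2$, this proves (ii) and the first bound in (i).

By \eqref{exp} and \eqref{mu1},
\[
|\Theta|\lesssim\frac{\eps T^{-1/2}}{\lra q^b+\eps T^{1/2}}+\eps T^{-1-a}.
\]
The second bound in (i) then follows from \eqref{a2} and \eqref{pt2}.

Finally, \eqref{pt2} shows that $t|D^2v|\to0$ uniformly as $t\to\infty$. For fixed $(q,\omega)$, \eqref{exp} and Lemma \ref{mu} give
\[
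t\,\Theta=\frac{\eps t^{1/2}\varphi_{qq}}{t^{-1/2}\mu}\longrightarrow\frac{\eps A}{\eps GA}=\frac1G .
\]
Part (iii) now follows from \eqref{a2}. \qed

\section{Examples}\label{s8}

In this section, $\partial$ again denotes physical derivatives. Let
\[
\mathfrak h(\varrho)=\int_{\bar\varrho}^\varrho\frac{p'(z)}z\,dz
\]
be the enthalpy. Near $\bar\varrho$, the density and the squared sound speed $c_{\rm s}^2=p'(\varrho)$ are smooth functions of $\mathfrak h$. We have
\[
c_{\rm s}^2=1+(G_0-2)\mathfrak h+O(\mathfrak h^2).
\]

\subsection{The 2D compressible Euler equations with no vorticity}
Set $V=\nabla u$, and define $\varrho$ by Bernoulli's law $\mathfrak h=-u_t-\frac12|\nabla u|^2$. Then the momentum equation in \eqref{euler} holds, and the mass equation is equivalent to
\[
-u_{tt}-2u_iu_{ti}-u_iu_ju_{ij}+c_{\rm s}^2\Delta u=0 .
\]
This equation has the form \eqref{qwe}. Its quadratic part is $-2u_iu_{ti}-(G_0-2)u_t\Delta u$, so $G\equiv2+(G_0-2)=G_0$.

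The data in Corollary \ref{cor1} correspond to
\[
u_1=-\eps^{-1}\mathfrak h\big(\bar\varrho(1+\eps\varrho_0)\big)-\frac\eps2|\nabla u_0|^2 .
\]
Hence $\|(0,u_1+\varrho_0)\|_{2a}\lesssim\eps$. Note that $1/2<2a<1$. Also,
\[
(2a+\tfrac12)(6-8a)-3=8a(1-2a)>0,
\]
so \eqref{ab} gives $b<2a+1/2$. By Lemma \ref{lin}(b), the radiation fields of $(u_0,u_1)$ and $(u_0,-\varrho_0)$ differ by $O(\eps)$ in $[\,\cdot\,]_b$. Therefore $(u_0,u_1)$ is $(a,b,2M)$-admissible for small $\eps$. Corollary \ref{cor1} follows from Theorem \ref{main}. \qed

\subsection{Steady supersonic flows in three dimensions}
Let $V=\nabla(\mathcal Mx_3+u)$ and $\mathfrak h=\frac12(\mathcal M^2-|V|^2)$. The steady Euler equations reduce to
\[
\sum_{i,j=1}^3(c_{\rm s}^2\delta_{ij}-V_iV_j)\,\partial_i\partial_ju=0 .
\]
Put $x_3=\ell t$, where $\ell=\sqrt{\mathcal M^2-1}$. In the variables $(t,x_1,x_2)$, this equation has the form \eqref{qwe}. Its quadratic part is
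\[
-(G_0-2)\mathcal M\,u_3\sum_{j=1}^3u_{jj}-2\mathcal M\sum_{j=1}^3u_ju_{3j}.
\]
To compute $G$, we replace $\nabla$ by $\xi=(\omega,-1/\ell)$, which satisfies $|\xi|^2=\mathcal M^2/\ell^2$. This gives
\[
G\equiv-G_0\mathcal M\xi_3|\xi|^2=G_0\mathcal M^3\ell^{-3}\ne0 .
\]
By Remarks \ref{open} and \ref{exist}, Theorem \ref{main} applies to a nonempty open set of arbitrarily small data. By part (i), the resulting flows are supersonic and converge to the uniform stream at infinity. By part (iii), they are nonuniform. This proves Corollary \ref{cor2}. \qed

\begin{thebibliography}{99}
\bibitem{ASY} L. Abbrescia, J. Speck and D. Yu, \emph{Two global stability theorems for small-data 3D compressible Euler solutions: Unique maximal globally hyperbolic developments with gradient-blowup \& smooth global existence in the entire spacetime}, arXiv:2609.08158.
\bibitem{Al93} S. Alinhac, \emph{Temps de vie des solutions r\'eguli\`eres des \'equations d'Euler compressibles axisym\'etriques en dimension deux}, Invent. Math. 111 (1993), 627--670.
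\bibitem{Al99a} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. 149 (1999), 97--127.
\bibitem{Al99b} S. Alinhac, \emph{Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions, II}, Acta Math. 182 (1999), 1--23.
\bibitem{Al01} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001), 597--618.
\bibitem{CEHS} G. Chen, F. El-Katri, Y. Hu and Y. Shen, \emph{Global solution and singularity formation for the supersonic expanding wave of compressible Euler equations with radial symmetry}, arXiv:2404.07830.
\bibitem{Chr} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, European Mathematical Society, 2007.
\bibitem{EK} F. El-Katri, \emph{Long-time nonlinear stability of large-amplitude radial rarefactive flows for the multidimensional compressible Euler equations}, arXiv:2610.04901.
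\bibitem{Gra} M. Grassin, \emph{Global smooth solutions to Euler equations for a perfect gas}, Indiana Univ. Math. J. 47 (1998), 1397--1432.
\bibitem{Hor} L. H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.
\bibitem{John} F. John, \emph{Blow-up for quasilinear wave equations in three space dimensions}, Comm. Pure Appl. Math. 34 (1981), 29--51.
\bibitem{Kla} S. Klainerman, \emph{Uniform decay estimates and the Lorentz invariance of the classical wave equation}, Comm. Pure Appl. Math. 38 (1985), 321--332.
\bibitem{Lin} H. Lindblad, \emph{Global solutions of quasilinear wave equations}, Amer. J. Math. 130 (2008), 115--157.
\bibitem{Ram} M. A. Rammaha, \emph{Formation of singularities in compressible fluids in two-space dimensions}, Proc. Amer. Math. Soc. 107 (1989), 705--714.
\bibitem{Ser} D. Serre, \emph{Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible}, Ann. Inst. Fourier 47 (1997), 139--153.
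\bibitem{Sid} T. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. 101 (1985), 475--485.
\bibitem{Wang} Q. Wang, \emph{On global dynamics of 3-D irrotational compressible fluids}, arXiv:2407.13649.
\bibitem{Whi} G. B. Whitham, \emph{Linear and nonlinear waves}, Wiley, 1974.
\bibitem{Yu21} D. Yu, \emph{Modified wave operators for a scalar quasilinear wave equation satisfying the weak null condition}, Comm. Math. Phys. 382 (2021), 1961--2013.
\bibitem{Yu} D. Yu, \emph{Nontrivial global solutions to some quasilinear wave equations in three space dimensions}, arXiv:2204.12870.
\bibitem{Yu26} D. Yu, \emph{Global existence for a scalar quasilinear wave equation in two space dimensions beyond the cubic null condition}, arXiv:2609.14908.
\end{thebibliography}

\end{document}
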